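\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}

\def\F{{\cal F}}
\def\sd{\mathbin{\triangle}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}{\noindent {\bf Proof\,\ }}{\hfill\mbox{\ $\Box$} \smallskip}

\begin{document}

\title{Notes on counting breakpoints and Pareto optima\\
of global minimum cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We show that the global minimum cut of an undirected graph with $n$ nodes,
whose nonnegative capacities depend linearly on a parameter, has
$O(n \log n)$ breakpoints. The previous bound was $O(n^3)$.
We also construct outerplanar graphs with $\Omega(n \log n)$ breakpoints,
so the new bound is tight.
Moreover, for any fixed number $t \ge 2$ of capacity functions, we reduce
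the bound on the number of Pareto-optimal cuts from $O(n^{3t-1})$ to
$\tilde{O}(n^t)$, which is tight up to a polylogarithmic factor.
\end{abstract}

\section{Introduction}

The global minimum cut is a basic measure of the connectivity of a network.
Let $G$ be an undirected graph with $n$ nodes and $m$ edges, and suppose
that the capacity of each edge is a linear function of a parameter $x$,
nonnegative on a given interval.
The capacity $\lambda(x)$ of the minimum cut is the lower envelope of
exponentially many lines, one for each cut, and hence it is a concave chain.
Equivalently, we give two capacities to each edge, plot each cut as a point
in the plane, and take the lower left convex hull of the points.
We write $K(n)$ for the maximum number of linear pieces of $\lambda(x)$.
The question of how many pieces are possible was posed explicitly by
McCormick~\cite{Mc13}.

For minimum $s$-$t$ cuts, the number of pieces can be
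exponential~\cite{Ca83}.
For global cuts, Mulmuley~\cite{Mu99} obtained the first nontrivial upper
bound, and Aissi, Mahjoub, McCormick and Queyranne~\cite{AMMQ15} proved
$K(n) = O(n^3)$.
Karger~\cite{Ka16} showed that $O(n^{t+1})$ cuts can be minimum for some
positive combination of $t$ capacity functions, and gave examples with
$\Omega(n^{t/2})$ such cuts. One parameter corresponds to $t=2$.
To our knowledge, the best bounds on $K(n)$ have remained $\Omega(n)$ and
$O(n^3)$. Note that a cycle with equal capacities has $\binom{n}{2}$
minimum cuts, but they give only one piece.

We prove that $K(n) = \Theta(n \log n)$.
It follows that the whole chain can be computed in $\tilde{O}(mn)$
randomized time, where $\tilde{O}$ hides polylogarithmic factors.
The earlier bounds for this task were $O(n^4 \log n)$ randomized
time~\cite{Ka16} and $O(mn^4 \log n + n^5 \log^2 n)$ deterministic
time~\cite{AMMQ15}; one can also trace the chain in $O(mn + n^2 \log n)$
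time per breakpoint~\cite{AMQ19}.

Our accounting resembles the way Katoh and Tokuyama~\cite{KT01} treat peaks of
$k$-levels and of the longest edge in a parametric minimum spanning tree.
They avoid tracing the trajectory. Instead, they bound the number of peaks
in an interval by a count of elements of the minimum base, and these counts
sum to at most the rank over disjoint intervals.
They also contract the part of the graph that stays fixed during an interval
into super nodes.
We divide the parameter range into intervals,
contract the graph in each interval, and charge the super nodes to edges of
two minimum spanning trees. This leaves $O(n)$ super nodes in all the
intervals together.
As in~\cite{AMMQ15}, the cuts of one interval are near-minimum for a single
capacity function, so the known bound on near-minimum cuts~\cite{Ka00}
already gives $K(n) = O(n^2)$.
To go further, we compare each cut with an earlier and a later one, and
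deduce that the cuts concentrate around a non-crossing pattern at every scale.

A second natural question is how many cuts can be Pareto-optimal for $t$
capacity functions, where $t \ge 2$ is a constant.
Armon and Zwick~\cite{AZ06} enumerated these cuts in pseudo-polynomial time,
and Aissi et al.~\cite{AMMQ15} gave an $\tilde{O}(n^5)$ bound for $t=2$.
Beideman, Chandrasekaran and Xu~\cite{BCX23} proved an $O(n^{3t-1})$ upper
bound, which they report was found independently by Zenklusen, and an
$\Omega(n^t)$ lower bound.
Starting from the same charging scheme, we prove an $\tilde{O}(n^t)$ upper
bound, and thus determine the exponent.
A cut that is minimum for a positive combination is Pareto-optimal, so this
also improves Karger's $O(n^{t+1})$ bound for every $t \ge 2$.

\section{Preliminaries}
\subsection{Cuts and tree packing}

Let $G=(V,E)$ be connected; parallel edges are allowed.
A cut is a partition of $V$ into two nonempty sides.
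Unless stated otherwise, we represent it by the side $X$ that avoids a fixed
root node, and $\delta X$ is the set of edges with exactly one end in $X$.
For a capacity function $c$, we write $c(X)$ for $c(\delta X)$, and $c(U,W)$
for the capacity of the edges between disjoint node sets $U$ and $W$.
An edge {\em touches} a node set if it has an end in the set.

If $X$ and $Y$ are different cuts, their symmetric difference $X \sd Y$ is a
cut different from both. We have $\delta(X \sd Y) = \delta X \sd \delta Y$,
and hence
\begin{equation}\label{eq:sd}
c(X \sd Y) = c(X) + c(Y) - 2c(\delta X \cap \delta Y).
\end{equation}

We need the following fractional form of the tree packing
theorem~\cite{NW61,Tu61}. Its use for counting cuts is due to
Karger~\cite{Ka00}.

\begin{theorem}[Nash-Williams, Tutte]\label{thm:pack}
If $w \ge 0$ and $w(X) \ge 1$ for every cut $X$, there is a random spanning
tree $T$ such that $\Pr[e \in T] \le 2w(e)$ for every edge $e$.
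\end{theorem}

\subsection{Charging to edges of a minimum spanning tree}

Fix a constant $\gamma > 1$ and a positive capacity function $c$.
For an integer $j$, let $E(j)$ be the union of $\delta X$ over all cuts with
$c(X) \le \gamma^j$, and put
\[ d_c(j) = c(E(j))/\gamma^j . \]
This quantity plays the role of the count $d(I)$ of tree edges
in~\cite{KT01}. The next lemma is a form of a known inequality from cut
sparsification~\cite{BK15}; we include a proof.

\begin{lemma}\label{lem:charge}
$\sum_j d_c(j) = O(n)$.
\end{lemma}
\begin{proof}
Give each edge $e$ an independent exponential length with rate $c(e)$, and
take the minimum spanning tree.
An edge $e \in E(j)$ lies in a cut of capacity at most $\gamma^j$, and it
belongs to the tree if it is the shortest edge of that cut.
Thus, the probability that $e$ is a tree edge with length in
$(\gamma^{-j-1}, \gamma^{-j}]$ is at least
\[
\int_{\gamma^{-j-1}}^{\gamma^{-j}} c(e) \exp(-\gamma^j \tau)\, d\tau
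= \bigl(\exp(-1/\gamma) - \exp(-1)\bigr)\, c(e)/\gamma^j .
\]
Hence, $d_c(j)$ is at most a constant times the expected number of tree
edges with lengths in this interval.
The intervals are disjoint, and the tree has $n-1$ edges.
\end{proof}

\section{Counting all breakpoints of the minimum cut}

We restrict $x$ to a closed bounded interval that meets the interior of every
piece, and rescale it to $[0,1]$.
The capacity function becomes $c_x = (1-x)c_0 + x c_1$ with
$c_0, c_1 \ge 0$.
We assume that $G$ is connected, since otherwise $\lambda(x) = 0$.

We may also assume that $c_0$ and $c_1$ are positive and that different cuts
give different lines. Indeed, fix a parameter value in the interior of each
piece. Every cut that is minimum there gives the line of that piece.
A small perturbation creates no new minimum cut at these values, and so it
does not decrease the number of pieces.

Now each piece belongs to exactly one cut $X$, which we call an
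{\em optimal cut}. We fix a value $x(X)$ in the interior of the piece, and
call it the {\em time} of $X$. At this time, $X$ is the unique minimum cut.
The lines of two optimal cuts cross between their times.
Hence, in the order of time, $c_0(X)$ increases and $c_1(X)$ decreases.

The {\em super nodes} of a family of cuts are the classes of nodes that no
cut of the family separates.

\begin{lemma}\label{lem:group}
The optimal cuts can be divided into groups that have $O(n)$ super nodes in
total. For each group, there is a positive capacity function $w$ such that
$w(X) \ge 1$ for all cuts, and $w(X) \le 5/4$ for the cuts in the group.
\end{lemma}
\begin{proof}
Put $\gamma = 5/4$, $\alpha(X) = \lceil \log_\gamma c_0(X) \rceil$ and
$\beta(X) = \lceil \log_\gamma c_1(X) \rceil$.
Let $X$ be the earliest cut that is not yet in a group.
The remaining cuts with the same $\alpha$ as $X$ form a consecutive run
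starting at $X$, and so do those with the same $\beta$.
We make the longer run a group, and repeat.
The first cuts of consecutive groups differ in both $\alpha$ and $\beta$.
By monotonicity, each value of $\alpha$ or of $\beta$ occurs in at most two
groups.

Let $R$ be the first cut of a group if $\alpha$ is constant on the group, and
the last cut otherwise. In both cases, every cut $Y$ of the group has
$\alpha(Y) \le \alpha(R)$ and $\beta(Y) \le \beta(R)$.
Hence, $c_0(Y) \le \gamma c_0(R)$ and $c_1(Y) \le \gamma c_1(R)$, and
$w = c_x / c_x(R)$ with $x = x(R)$ has the required property.

Let $U$ be the union of $\delta Y$ over the group.
Each super node is a side of a cut whose edges are all in $U$.
Thus, the number of super nodes is at most
\[
2w(U) \le 2 \max\Bigl\{ \frac{c_0(U)}{c_0(R)}, \frac{c_1(U)}{c_1(R)} \Bigr\}
\le 2\gamma \bigl( d_{c_0}(\alpha(R)) + d_{c_1}(\beta(R)) \bigr).
\]
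The sum over all groups is $O(n)$ by Lemma~\ref{lem:charge}.
\end{proof}

If we contract node sets that an optimal cut does not split, the cut remains
the unique minimum at its time. Thus, we can count each group in its own
contracted graph.
The count rests on the following lemma, which obtains information about a
cut from the two ends of a time interval around it.

\begin{lemma}\label{lem:half}
Let $Y$, $X$ and $Y'$ be optimal cuts with $x(Y) < x(X) < x(Y')$, and let $W$
be a node set containing $X \sd Y$ and $X \sd Y'$.
At time $x(X)$, the edges of $\delta X$ touching $W$ carry more than half of
the capacity of $X$.
\end{lemma}
\begin{proof}
Let $H$ be the set of edges of $\delta X$ that do not touch $W$.
Then $H \subseteq \delta X \cap \delta Y$.
At $y = x(Y)$ we have $c_y(X \sd Y) > c_y(Y)$, and (\ref{eq:sd}) gives
$c_y(X) - 2c_y(H) > 0$. The same holds at $y = x(Y')$.
The expression is linear in $y$, so it is positive at $x(X)$.
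\end{proof}

We first treat the case where the cuts are intervals of nodes.

\begin{lemma}\label{lem:interval}
In a graph with nodes $0,1,\ldots,k$, there are $O(k \log k)$ optimal cuts of
the form $\{i, i+1, \ldots, j-1\}$ with $1 \le i < j \le k$.
\end{lemma}
\begin{proof}
We regard each such optimal cut as a point $(i,j)$, lying in row $i$ and
column $j$. Put $L = \lceil \log_2 k \rceil$.
For $0 \le s \le L$, divide $\{1,\ldots,2^L\}$ into $2^{L-s}$ consecutive
blocks of size $2^s$.
A product $I \times J$ of two of these blocks is a {\em square} of level $s$,
and it is {\em diagonal} if $I=J$.
A point in a square with $I<J$ is {\em surrounded} if the square contains
both an earlier and a later point in its row, and also both an earlier and a
later point in its column.
Such a square has at most $4 \cdot 2^s$ points that are not surrounded, since
each of them is the earliest or the latest in a row or a column.

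We claim that at most $4 \cdot 2^{L-s}$ squares of level $s$ have a
surrounded point.
For a block $I = \{a,\ldots,b\}$, put $V(I) = \{a,\ldots,b-1\}$.
Suppose that $X$ is surrounded in $I \times J$, and let $x = x(X)$.
Lemma~\ref{lem:half} applies with $W = V(J)$ by using the row, and with
$W=V(I)$ by using the column.
Therefore, the edges of $\delta X$ touching both sets have a larger
$c_x$-capacity than those touching neither.
Let $P$ be the set of nodes $v$ with $\max I \le v < \min J$, and let $Q$ be
the set of nodes with $v < \min I$ or $v \ge \max J$.
An edge between $P$ and $Q$ lies in $\delta X$ and touches neither set.
Hence $c_x(V(I),V(J)) > c_x(P,Q)$, and so
\[ c_p(V(I),V(J)) > c_p(P,Q) \]
for some $p \in \{0,1\}$. We give the color $p$ to the pair $(I,J)$.

Suppose that $(I,J)$ and $(I',J')$ have the same color $p$ and $I<I'<J<J'$.
Since $V(I') \subseteq P$ and $V(J') \subseteq Q$, we have
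$c_p(V(I),V(J)) > c_p(V(I'),V(J'))$.
For the sets $P'$ and $Q'$ of the second pair, we have $V(J) \subseteq P'$
and $V(I) \subseteq Q'$, which gives the opposite inequality.
This is a contradiction.
Thus, the pairs of one color form an outerplanar graph on the blocks, which
has at most $2 \cdot 2^{L-s}$ edges. The claim follows.

Now assign each point to its square at the lowest level $s$ where the square
is diagonal or the point is surrounded. We have $1 \le s \le L$.
At most $5 \cdot 2^{L-s}$ squares of level $s$ receive points.
A point assigned to such a square lies in one of its four subsquares of level
$s-1$; this subsquare is not diagonal, and the point is not surrounded in it.
So the square receives at most $16 \cdot 2^{s-1}$ points.
The total is at most $40 L \cdot 2^L$.
\end{proof}

Next, we reduce a group to intervals.
Related reductions are the polygon representation of near-minimum
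cuts~\cite{Be95} and the decomposition of a spanning tree into heavy
paths~\cite{MN20}.
We use the min-wise sampling of Broder~\cite{Br97}, which loses only a
constant factor.

\begin{proposition}\label{prop:group}
A group $\F$ with $N$ super nodes has $O(N \log N)$ cuts.
\end{proposition}
\begin{proof}
Contract the super nodes, and take the random tree $T$ of
Theorem~\ref{thm:pack} for the function $w$ of the group.
A cut of $\F$ contains at least one edge of $T$, and at most $5/2$ edges in
expectation. Hence, it contains at most two with probability at least $1/4$.
Fix $T$ so that this happens for at least $|\F|/4$ cuts.
A cut is determined by the tree edges that it contains, so at most $N-1$ cuts
contain exactly one.

For $e \in T$, let $A_e$ be the edge set of the cut formed by the two
components of $T-e$.
Give the edges of the graph independent exponential lengths with rates $w$,
and let $z(e)$ be the shortest edge of $A_e$.
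Suppose that $X \in \F$ contains exactly two tree edges $e$ and $f$.
Then $\delta X = A_e \sd A_f$, and (\ref{eq:sd}) gives
$w(A_e \cap A_f) \ge (2 - 5/4)/2 = 3/8$.
We have $z(e) = z(f)$ if the shortest edge of $A_e \cup A_f$ lies in
$A_e \cap A_f$. This has probability
\[ \frac{w(A_e \cap A_f)}{w(A_e \cap A_f) + w(X)} \ge \frac{3}{13}. \]
Fix the lengths so that at least $\frac{3}{13}(|\F|/4 - N)$ cuts of $\F$ have
exactly two tree edges, with the same value of $z$.

The values of $z$ divide the edges of $T$ into classes.
All edges of a class lie on one path of $T$, namely the path between the ends
of their common edge $z(e)$.
Let $e_1,\ldots,e_k$ be a class, in the order along the path.
Removing it from $T$ leaves components $V_0,\ldots,V_k$, where $e_i$ joins
$V_{i-1}$ and $V_i$.
The cut with tree edges $e_i$ and $e_j$, $i<j$, has the side
$V_i \cup \cdots \cup V_{j-1}$.
After contracting the components, Lemma~\ref{lem:interval} shows that
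$O(k \log k)$ of these cuts are optimal.
The sizes of the classes sum to $N-1$, and the proposition follows.
\end{proof}

Lemma~\ref{lem:group} and Proposition~\ref{prop:group} together give our
upper bound.

\begin{theorem}\label{thm:upper}
If the capacities of an undirected graph with $n$ nodes are linear in $x$ and
nonnegative on an interval, then $\lambda(x)$ has $O(n \log n)$ breakpoints in
the interval.
\end{theorem}

The method of Eisner and Severance~\cite{ES76} constructs a concave chain with
$K$ pieces by solving $O(K)$ non-parametric instances.
A minimum cut can be found in $O(m \log^3 n)$ time with high
probability~\cite{Ka00}, and in $O(mn + n^2 \log n)$ time
deterministically~\cite{NI92}. Hence we obtain:

\begin{corollary}
All breakpoints of $\lambda(x)$ in $[0,1]$ can be computed with high
probability in $O(mn \log^4 n)$ time, and deterministically in
$O(mn^2 \log n + n^3 \log^2 n)$ time.
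\end{corollary}

\subsection{A matching lower bound}

The logarithmic factor cannot be removed, even for a cycle with non-crossing
chords.

\begin{theorem}\label{thm:lower}
For $n = 2^L \ge 4$, there is an outerplanar graph with $n$ nodes for which
$\lambda(x)$ has at least $n \log_2 n - n + 1$ pieces in $[0,1]$.
\end{theorem}
\begin{proof}
For $0 \le h < L$, put
\[
\sigma_h = 8^{-2^h}, \qquad \epsilon_h = \sigma_h^2/2 - \sigma_h, \qquad
g_h = n - 2^h + \epsilon_h ,
\]
and put $g_L = 0$. Since $-1/8 < \epsilon_h < 0$, we have
$g_0 > g_1 > \cdots > g_L$.

Place edges $e_0,\ldots,e_{n-1}$ around a cycle, sorted by the reversed
$L$-bit representations of their indices.
For $1 \le h \le L$, each residue class of indices modulo $2^h$ then forms an
arc. Join the two ends of each such arc by a chord of constant capacity
$(g_{h-1} - g_h)/2$.
Any two arcs are nested or edge-disjoint, so the graph is outerplanar
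(parallel edges can be merged).
Give $e_k$ the capacity $M + 8^k x - k$.
We take $M$ so large that, on $[0,1]$, all capacities are positive and every
minimum cut has exactly two cycle edges.

Consider the cut with cycle edges $e_k$ and $e_{k-D}$, where $D \ge 1$, and let
$2^\nu$ be the largest power of two dividing $D$.
The cut contains a chord if and only if the arc of the chord contains exactly
one of the two edges. There are two such chords for each $h > \nu$ and none for
$h \le \nu$, so the chords contribute $g_\nu$. The capacity of the cut is
\[ 2M + n - 2k + 8^k x (1 + 8^{-D}) + (D - 2^\nu) + \epsilon_\nu . \]

Fix $h$ and $p$ with $0 \le h < L$ and $2^h \le p < n$, and let
$x = (1-\sigma_h) 8^{-p}$.
After subtracting $2M + n - 2p$, the capacity becomes
\[
\phi = -2(k-p) + 8^{k-p}(1-\sigma_h)(1 + 8^{-D}) + (D - 2^\nu) + \epsilon_\nu .
\]
If $k<p$, then $\phi > 2 - 1/8$.
If $k>p$, then $\phi > 7 \cdot 8^{k-p-1} - 2(k-p) - 1/8 > 4$.
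If $k=p$ and $D \ne 2^\nu$, then $D - 2^\nu \ge 2$ and $\phi > 2 - 1/8$.
In the remaining case, $k=p$ and $D = 2^\nu$, we have
\[ \phi = 1 - \sigma_h - \sigma_h^2/2 + (\sigma_\nu - \sigma_h)^2/2 . \]
This is minimized only by $\nu = h$, where it is less than $1$.
Thus, the cut with cycle edges $e_p$ and $e_{p-2^h}$ is the unique minimum at
$x$. Different pairs $(h,p)$ give different cuts, and the number of pairs is
$\sum_{h<L} (n - 2^h) = nL - n + 1$.
\end{proof}

For other values of $n$, we attach pendant nodes by edges of very large
capacity.

\begin{corollary}
$K(n) = \Theta(n \log n)$.
\end{corollary}

\section{Pareto-optimal cuts for several capacities}

We turn to a graph with nonnegative capacity functions $c_1,\ldots,c_t$.
Here $t \ge 2$ is fixed, and all implicit constants may depend on $t$.
We assume that the graph is connected and that no edge has all its
capacities zero.
A cut $X$ is {\em Pareto-optimal} if no cut $Y$ has $c_i(Y) \le c_i(X)$ for all
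$i$ with at least one strict inequality.
Cuts with equal capacity vectors are counted separately.

We first remove ties. Adding a small positive multiple of $c_1 + \cdots + c_t$
to every $c_i$ makes all capacities positive, and it preserves strict
inequalities and equal vectors.
Next, choose much smaller edge values with distinct subset sums, add them to
$c_1$, and subtract them from $c_2$.
Cuts with equal vectors become incomparable.
Now every cut $X$ that was Pareto-optimal has the following property:
\begin{quote}
(P) \ For every cut $Y \ne X$, there is an index $i$ with $c_i(Y) > c_i(X)$.
\end{quote}
We call a family $\F$ of cuts {\em normal} if every $X \in \F$ satisfies (P)
and has $1/2 < c_i(X) \le 1$ for all $i$.
We bound the size of a normal family, and then sum over the scales by
Lemma~\ref{lem:charge}.

\subsection{Frames and covers}

Put $r = 16t$ and $\theta = 1/(32r)$.
Order the nodes as $v_1,\ldots,v_n$, where $v_1$ is the root.
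The {\em gap} $g$ lies between $v_g$ and $v_{g+1}$, and it is a {\em switch} of
$X$ if $X$ separates these two nodes.
A node is in $X$ if and only if an odd number of switches precede it.

A {\em frame} of $\F$ consists of disjoint intervals $R_1 < \cdots < R_k$ of
gaps, called {\em ranges}, and positive integers $r_1,\ldots,r_k$ with sum at
most $r$. We require that every cut of $\F$ has exactly $r_l$ switches in
$R_l$, and that all cuts of $\F$ have the same switches outside the ranges.
The {\em rank} of the frame is $\sum_l (2r_l - 1)$, which is less than $2r$.
The rank decreases if we drop a range, or if we split a range into several
that contain switches.

Edge sets $E_1,\ldots,E_t$ form a {\em cover} of $\F$ with error $\eta$ if
\[
c_i\bigl(\delta(X \sd Y) \setminus E_i\bigr) \le \eta
\quad \mbox{for all $X,Y \in \F$ and all $i$.}
\]
We write $N_i = 1 + c_i(E_i)$.
For $0 \le \rho \le 2r$, let $f(\rho)$ be the supremum of $|\F| / \prod_i N_i$
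over all normal families in graphs with $n$ ordered nodes that have a frame of
rank at most $\rho$, and over all their covers with error $1/8 - 2\theta\rho$.
A family with an empty frame has at most one cut, so $f(0)=1$.

In the next two subsections, we fix such a family $\F$, with a nonempty frame
and a cover, and bound its size in terms of $f(\rho-1)$.

\subsection{A range with an even number of switches}

We need to localize cuts that have private nodes.
The proof uses a random threshold, as in rounding methods for cut
problems~\cite{CKR00}.

\begin{lemma}\label{lem:local}
Let a normal family $\F'$ be divided into classes $\F_J$, and choose a side
$X$ of each cut. Suppose that each chosen side has a node that is in no chosen
side of another class.
Then there are node sets $U_J$, with each node in $O(1)$ of them, such that at
least half of the cuts have the following property:
if $X \in \F_J$, then for some $i$ the edges of $\delta X$ not touching $U_J$
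have $c_i$-capacity at most $\theta$.
\end{lemma}
\begin{proof}
Let $p(v)$ be the number of chosen sides containing $v$, and let $p_J(v)$ be
the number of those in $\F_J$.
Put $h_J(v) = \ln(p(v)/p_J(v))$ if $p_J(v)>0$, and $h_J(v) = \infty$ otherwise.
Let $\Lambda = 4t/\theta$ and $U_J = \{v : h_J(v) \le \Lambda\}$.
A node is in at most $\exp(\Lambda)$ of these sets.

Choose $\tau$ uniformly from $[0,\Lambda]$.
For $X \in \F_J$, put $L_X = \{v \in X : h_J(v) \le \tau\}$.
This is a subset of $U_J$, and it is nonempty because a private node has
$h_J(v) = 0$.
An edge of $\delta L_X \setminus \delta X$ has both ends in $X$, and an edge
$uv$ inside $X$ is in $\delta L_X$ with probability at most
$|h_J(u) - h_J(v)|/\Lambda$.
Since $\min\{a,b\}\,|\ln(a/b)| \le |a-b|$ for positive $a$ and $b$, we have
\[
\sum_J \sum_{X \in \F_J:\, u,v \in X} |h_J(u) - h_J(v)|
\le |p(u) - p(v)| + \sum_J |p_J(u) - p_J(v)| .
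\]
The right side is at most twice the number of cuts of $\F'$ separating $u$
and $v$. With $w = c_1 + \cdots + c_t$, the expectation of
$\sum_X w(\delta L_X \setminus \delta X)$ is therefore at most
$(2/\Lambda) \sum_X w(X) \le \theta |\F'|/2$.
So, for some $\tau$, at least half of the cuts have
$w(\delta L_X \setminus \delta X) \le \theta$.

Consider such a cut. If $L_X = X$, every edge of $\delta X$ touches $U_J$.
Otherwise, (P) gives an index $i$ with $c_i(L_X) > c_i(X)$, and hence
$c_i(\delta X \setminus \delta L_X) < c_i(\delta L_X \setminus \delta X)
\le \theta$. All edges of $\delta L_X$ touch $U_J$.
\end{proof}

\begin{proposition}\label{prop:even}
If some $r_l$ is even, then $|\F| \le O(\log n)\, f(\rho-1) \prod_i N_i$.
\end{proposition}
\begin{proof}
Bisect $R_l$ recursively, and give each cut the smallest interval $J$ of the
bisection that contains all its switches in $R_l$.
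Losing a factor $O(\log n)$, we keep only cuts whose intervals have one common
depth, and we classify them by $J$. Different classes have disjoint intervals.

Let $g$ be the first switch of a kept cut $X$ in $R_l$.
Within $R_l$, the node $v_{g+1}$ is preceded by one switch of $X$, and by $0$
or $r_l$ switches of any cut in another class.
The number of switches before $R_l$ is the same for all cuts.
Thus, Lemma~\ref{lem:local} applies, either to the sides avoiding the root or
to their complements.
Losing another factor $2t$, we keep only cuts that have the property of the
lemma for one common index $i$.

For each class that is still nonempty, replace $E_i$ by the set $E_i^J$ of its
edges touching $U_J$. This gives a cover of the class, with the error
increased by at most $2\theta$.
Each edge touches $O(1)$ of the sets $U_J$, so $\sum_J c_i(E_i^J) = O(N_i)$.

The number of nonempty classes is also $O(N_i)$.
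To see this, fix $Y \in \F$, and take a kept cut $X$ in the class of $J$.
By the definition of a cover,
$c_i(\delta X \setminus (E_i \cup \delta Y)) \le 1/8$.
Hence, the edges of $E_i \cup \delta Y$ touching $U_J$ have $c_i$-capacity at
least $1/2 - 1/8 - \theta > 1/4$, whereas $c_i(E_i \cup \delta Y) \le N_i$.
Thus $\sum_J (1 + c_i(E_i^J)) = O(N_i)$.

Finally, divide each class according to the number of switches in the left
half of $J$. Both halves contain switches, so we get fewer than $r$ families,
each with a frame of smaller rank. We apply the definition of $f(\rho-1)$ to
these families and add the bounds.
\end{proof}

\subsection{Ranges with odd numbers of switches}

Now suppose that every $r_l$ is odd.
For each cut of $\F$, put a {\em mark} at each of its switches in the ranges.
There are $M \le r|\F| \le r n^r$ marks. We order them from left to right,
breaking ties in a gap arbitrarily.
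Let $u_i(v)$ be the $c_i$-capacity of the edges of $E_i$ at $v$, and extend it
to node sets by summation, so that $u_i(V) < 2N_i$.
If a mark is preceded by $q$ marks and by the node set $W$, its
{\em position} is
\[
\frac{1}{t+1} \Bigl( \frac{q}{M} + \sum_{i=1}^t \frac{u_i(W)}{2N_i} \Bigr)
\in [0,1).
\]
A {\em block} of level $s$ and index $a$ is the set of marks of one range with
positions in $[a 2^{-s}, (a+1)2^{-s})$, provided that this set is nonempty.
Let $V(B)$ be the set of nodes between the first and the last mark of a block
$B$. These sets are disjoint for blocks of one level, and
\begin{equation}\label{eq:block}
|B| - 1 \le (t+1) M 2^{-s}, \qquad u_i(V(B)) \le 2(t+1) N_i 2^{-s}.
\end{equation}
We use the levels from $0$ up to the first one at which every block is a
single mark. There are $O(\log n)$ of them.

Let $B$ and $B'$ be blocks of one level, in different ranges $R_l$ and
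$R_{l'}$. We call them {\em linked} if there are an index $i$ and cuts
$X,Y \in \F$, whose marks in these two ranges all lie in $B$ and $B'$, such that
\[ c_i(V(B),V(B')) > c_i(\delta X \cap \delta Y)/(8r^2). \]
The next lemma is the counterpart of the non-crossing property in
Lemma~\ref{lem:interval}.

\begin{lemma}\label{lem:link}
There are $O(2^s)$ linked pairs at level $s$.
\end{lemma}
\begin{proof}
Fix $l$, $l'$ and $i$. Let $(B,B')$ be a linked pair with indices $(a,a')$ and
witnesses $X,Y$. Let $(H,H')$ be a pair of blocks in the same two ranges, with
indices $b \ne a$ and $b' \ne a'$.
The number of switches of $X$ before a node of $V(H)$ is a constant depending
only on $l$, plus $r_l$ if $b>a$. The same holds for $Y$, and similarly for
$H'$. Since $r_l$ and $r_{l'}$ are odd, one of two rules holds for all such
pairs: $X$ and $Y$ both separate $V(H)$ from $V(H')$ whenever
$(b-a)(b'-a')>0$, or they do so whenever $(b-a)(b'-a')<0$.

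Classify the linked pairs by $a-a'$ in the first case, and by $a+a'$ in the
second. There are fewer than $2^{s+1}$ classes, and the witnesses of a pair
separate every other pair of its class.
In a class of $q$ pairs, take the one that minimizes
$\omega = c_i(V(B),V(B'))$. Its witnesses have
$c_i(\delta X \cap \delta Y) \ge (q-1)\omega$, and hence $q-1 < 8r^2$.
\end{proof}

Call a block {\em busy} if it is linked to more than $D$ blocks.
There are $O(2^s/D)$ busy blocks at level $s$.
Each has at least two marks, because $V(B)$ is nonempty, and so it has
$O(M2^{-s})$ marks by (\ref{eq:block}).
We can therefore choose $D = O(\log n)$, $D \ge 1$, so that at least half of
the cuts have no mark in a busy block of any level.
We call these cuts {\em quiet}.

A {\em cube} is a tuple $(B_1,\ldots,B_k)$ of blocks of one level, one in each
range. It {\em contains} the cuts of $\F$ whose marks all lie in its blocks.
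Two such cuts satisfy $X \sd Y \subseteq \bigcup_l V(B_l)$.
The cube is {\em full} if it contains two cuts whose sets of switches differ
in every range.

\begin{lemma}\label{lem:cube}
At level $s$, the number of full cubes without busy blocks is
$O(D^r \prod_i \min\{2^s, N_i\})$.
\end{lemma}
\begin{proof}
Take such a cube, and cuts $X,Y$ in it that differ in every range.
Then $X \sd Y$ meets every $V(B_l)$, at the node following the first gap of
$R_l$ where their switches differ.
The links divide $B_1,\ldots,B_k$ into connected components, and these divide
$X \sd Y$ into nonempty sets $Z_1,\ldots,Z_q$.
The two nodes just before and just after the marks of $B_1$ lie in no
$V(B_l)$, and both $X$ and $Y$ separate them. So no $Z_j$ equals $X$ or $Y$.

Blocks in different components are not linked.
Hence, for every $i$, the edges between different sets $Z_j$ have total
$c_i$-capacity at most $c_i(\delta X \cap \delta Y)/8 \le 1/8$.
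By (\ref{eq:sd}),
\begin{equation}\label{eq:sum}
\sum_j c_i(Z_j) \le c_i(X \sd Y) + c_i(\delta X \cap \delta Y)/4
\le c_i(X) + c_i(Y).
\end{equation}
By (P), each $Z_j$ exceeds $X$ in some capacity, and exceeds $Y$ in some
capacity. Let $Z_j$ make two choices of an index $i$, one for $X$ and one for
$Y$. We claim that each index is chosen at most twice.
Say $c_i(X) \ge c_i(Y)$.
If some $Z_j$ has $c_i(Z_j) > c_i(X)$, then by (\ref{eq:sum}) no other set can
choose $i$. Otherwise, $i$ is chosen only for $Y$, and at most twice because
$c_i(X) + c_i(Y) < 3c_i(Y)$.

By Hall's theorem, there are distinct indices $i(1),\ldots,i(q)$ such that
$c_i(Z_j) > 1/2$ for $i = i(j)$.
Of this capacity, at most $1/8$ goes to the other sets $Z_{j'}$, and at most
$1/8$ lies in $\delta(X \sd Y) \setminus E_i$. Thus $u_i(Z_j) > 1/4$, and some
block $B$ of the $j$-th component has $u_i(V(B)) > 1/(4r)$.
At level $s$, there are $O(\min\{2^s,N_i\})$ blocks with this property.

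We can now specify the cube as follows. Choose a rooted spanning forest of
its links, as a forest on $\{1,\ldots,k\}$, and the indices $i(j)$, in $O(1)$
ways. Choose a block as above for each root. Then choose each remaining block
among the at most $D$ blocks linked to its parent.
Since the indices $i(j)$ are distinct and $\min\{2^s,N_i\} \ge 1$ for all $i$,
the bound follows.
\end{proof}

\begin{proposition}\label{prop:odd}
If all $r_l$ are odd, then $|\F| \le O(\log^{r+1} n)\, f(\rho-1) \prod_i N_i$.
\end{proposition}
\begin{proof}
If a cube is not full, fix one of its cuts. Every cut in the cube agrees with
this one in some range. So the cuts in the cube form at most $k$ families, in
each of which a range can be dropped.
This proves the proposition if the unique cube of level $0$ is not full.

Otherwise, assign each quiet cut to the full cube of the largest level that
contains it. This is not the last level, and the cube has no busy block.
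We show that the cuts assigned to one cube $(B_1,\ldots,B_k)$ of level $s$
form $O(1)$ families with frames of smaller rank.
Each $B_l$ consists of at most two blocks of level $s+1$, and we classify the
cuts by the numbers of their marks in these blocks.
If a class uses only one block in each range, it lies in a cube of level $s+1$
that is not full, and we proceed as above.
Suppose that a class uses both blocks of some $B_l$, and let $g$ be the gap of
the last mark of the first block. Each cut of the class has two different
switches $g' \le g \le g''$ in $R_l$. Divide $R_l$ into the gaps before $g$,
the gap $g$, and the gaps after $g$, and classify again by the numbers of
switches in these three parts. At least two parts have switches, so the rank
decreases.

For these families, we can restrict each $E_i$ to the edges touching
$\bigcup_l V(B_l)$ without increasing the error.
By (\ref{eq:block}), the cube thus receives
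$O(f(\rho-1) \prod_i (1 + N_i 2^{-s}))$ cuts.
We multiply this by the bound of Lemma~\ref{lem:cube}, use
\[ \min\{2^s,N_i\}\,(1 + N_i 2^{-s}) \le 2N_i , \]
and sum over the $O(\log n)$ levels.
\end{proof}

\subsection{Summing over the scales}

Propositions~\ref{prop:even} and~\ref{prop:odd} give
$f(\rho) \le O(\log^{r+1} n) f(\rho-1)$, and hence
$f(2r) \le (\log n)^{O(t^2)}$.

\begin{theorem}\label{thm:pareto}
For fixed $t \ge 2$, a connected graph with $n$ nodes and nonzero nonnegative
capacity vectors in $\mathbb{R}^t$ has at most $n^t (\log n)^{O(t^2)}$
Pareto-optimal cuts.
\end{theorem}
\begin{proof}
After removing ties, classify the cuts by the integers
$j_i = \lceil \log_2 c_i(X) \rceil$, $1 \le i \le t$.
Consider one nonempty class, and divide each $c_i$ by $2^{j_i}$, so that the
class is normal.
By (P), every cut has capacity more than $1$ under $w = 2(c_1+\cdots+c_t)$.
A cut of the class contains at most $4t$ edges of the tree of
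Theorem~\ref{thm:pack} in expectation. So, for some tree, at least half of the
class contains at most $8t$ tree edges.

Order the nodes by a preorder traversal of this tree.
The tree paths between consecutive nodes use each edge at most twice, and hence
these cuts have at most $r = 16t$ switches.
The cuts with a given number of switches have a frame with a single range.
Taking every $E_i$ to be the union of $\delta X$ over the class, we get a cover
with error $0$.
Since $c_i(E_i) > 1/2$, we have $N_i \le 3c_i(E_i) \le 3 d_i(j_i)$, where $d_i$
is the function of Lemma~\ref{lem:charge} for the unscaled $c_i$ and
$\gamma = 2$.
The number of cuts in all classes is thus at most
\[
2r\, 3^t f(2r) \sum_{j_1,\ldots,j_t} \prod_{i=1}^t d_i(j_i)
= 2r\, 3^t f(2r) \prod_{i=1}^t \sum_j d_i(j) = O(n^t f(2r)).
\]
\end{proof}

The exponent $t$ is optimal by the example of~\cite{BCX23}.
Join two nodes by $t$ disjoint paths of about $n/t$ edges each, and give the
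edges of the $i$-th path the $i$-th unit vector.
Every cut with one edge from each path is Pareto-optimal.

\section{Concluding remarks}

For one parameter, the number of breakpoints is now known up to a constant
factor. However, we compute them by solving each minimum cut instance from
scratch, and we do not know whether the whole chain can be found in
$\tilde{O}(m)$ time. The capacities in Theorem~\ref{thm:lower} need $\Theta(n)$
bits, and it would be interesting to know the answer for integer coefficients
of polynomial size.

For Pareto-optimal cuts, we have determined only the exponent.
We expect that the polylogarithmic factor in Theorem~\ref{thm:pareto} can be
removed, but our induction loses logarithms at every step.
For $t \ge 3$, the theorem also bounds the number of facets of the parametric
minimum cut function by $\tilde{O}(n^t)$.
The case $t=2$ shows that facets can be far fewer than Pareto-optimal cuts, and
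their true number remains open.

\end{document}
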